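\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}

\begin{document}

\title[Betti numbers of the Milnor fibre]{On the Betti numbers of the Milnor fibre of the braid arrangement and sums of Gauss sums}
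\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Milnor fibre, braid arrangement, beta invariant, shuffle algebra, Gauss sum}
\subjclass[2020]{32S55, 52C35, 20F36, 11T24}

\begin{abstract}
Let $F_n$ be the Milnor fibre of the braid arrangement on $n$ strands. We determine all Betti numbers of $F_n$ asymptotically, uniformly in the degree and the coefficient field. Below the top degree they are asymptotic to those of the projectivised complement, and the top one is asymptotic to $n!/2$. The proof uses an inequality which bounds the cohomology of any local system on any arrangement complement by a sum over flags. A counterpart for quantum shuffle algebras gives, for monodromy eigenvalues of every order, the optimal vanishing slope for isotypic components of bounded Durfee size. As an application, we bound sums of Gauss sums of arbitrary order over the primes of $\Fq[x]$ with the expected exponent, when $q$ exceeds an explicit constant.
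\end{abstract}
\maketitle

\section{Introduction}

Let $W$ be a finite Coxeter group with $N$ reflections, and let $Q_0$ be a product of linear forms defining its complexified reflecting hyperplanes. The Milnor fibre $F=Q_0^{-1}(1)$ is a cyclic cover of degree $N$ of the projectivised hyperplane complement $U$. For $W=\Sym_n$ we denote these spaces by $F_n$ and $U_n$. They are affine of dimension $n-2$, and $U_n$ has Poincar\'e polynomial $(1+2t)(1+3t)\cdots(1+(n-1)t)$.

Finding the Betti numbers of $F_n$ is an old problem. The first one is known \cite{MP09}. Settepanella showed that $b_i(F_n)=b_i(U_n)$ for $i$ up to about $n/3$ \cite{Set04}, and Miller and Tosteson found the stable integral homology \cite{MT21}. Small cases have been calculated by machine \cite{Den02,Zha22}. In particular, Zhang obtained a chain complex for $F$ from the noncrossing partition lattice and computed $H_*(F_n;\Z)$ for $n\le6$. However, almost all of the homology lies near the top degree, far outside the stable range. There the standard inequalities $b_i(U)\le b_i(F)\le Nb_i(U)$ leave a gap of a factor $N$.

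In this paper we solve the problem asymptotically in every degree. We prove in Theorem~\ref{thm:main} that, as $n\to\infty$,
\[
b_i(F_n;\K)=(1+o(1))\,b_i(U_n)\quad(0\le i\le n-3),\qquad b_{n-2}(F_n;\K)=(1+o(1))\,\frac{n!}{2},
\]
uniformly in $i$ and in the field $\K$. For $i\le n-4$ the relative error is $O(n^{-1/3+\varepsilon})$. Thus the total Betti number is asymptotic to $n!$. Moreover, the torsion of $H_i(F_n;\Z)$ needs only $o(b_i(F_n))$ generators.

The main tool is Theorem~\ref{thm:flag}, which holds for every complex arrangement and every local system. It bounds the cohomology by that of tori attached to certain flags, weighted by products of beta invariants. It contains both the nonresonance theorem of Cohen, Dimca and Orlik \cite{CDO03} and the upper bound that follows from minimality \cite{DP03}. For constant coefficients it reduces to an identity of Gioan and Las Vergnas \cite{GLV18}; see also \cite{AB20}. The closest earlier result is due to Xie \cite{Xie26}. He bounds the Betti numbers of cyclic covers for real arrangements using one greatest common divisor for each chamber, determined by a single flat. Our estimates depend on taking the greatest common divisor over an entire flag. We also obtain the extension of his torsion-freeness theorem to complex arrangements, which he conjectured.

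We then consider the action of $\Sym_n$ on the Milnor fibre of $Q_0^2$. Let $\zeta\ne\pm1$ be a root of unity, and let $e$ be the smaller of the orders of $\zeta$ and $-\zeta$. By Theorem~\ref{thm:slope}, an irreducible representation can occur in the $\zeta$-eigenspace of the monodromy only in degrees at least $(1-2/e)n-c$. Here $c$ depends only on $e$ and the size of the Durfee square, and the slope is optimal. The flags are now replaced by Lyndon factorisations, and the tori by twisted Hochschild homology.

The hook components control the function field version of Patterson's problem on the bias of Gauss sums \cite{Pat78}. For a character of order $o$, Ma \cite{Ma26} bounds the sum of the normalised Gauss sums over primes of degree $n$ by $O(4^nq^{an})$, where $a=\frac12+2^{\omega(o)-1}/o$ and $\omega(o)$ is the number of primes dividing $o$. He reaches the exponent $\frac12+\frac1e$ when $e$ is a prime power, and up to $\varepsilon$ when $o=12$, and leaves the exponent for general orders open. In Theorem~\ref{thm:gauss} we obtain the exponent $\frac12+\frac1e$ for every order, with a power of $n$ in place of $4^n$, provided that $q>2^e$.

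The paper is arranged as follows. Section~\ref{sec:pre} contains notation and a vanishing lemma. The flag inequality is proved in Section~\ref{sec:flag} and applied to types $A$ and $B$ in Section~\ref{sec:milnor}. Section~\ref{sec:iso} treats isotypic components, and Section~\ref{sec:gauss} treats Gauss sums. Appendix~\ref{sec:app} compares our bounds with the tables of \cite{Zha22}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\K$ is a field and local systems have finite rank over $\K$. We write $P(Y,L;t)=\sum_i\dim H^i(Y,L)\,t^i$. The relation $f\preceq g$ means that $g-f$ has non-negative coefficients. Unless stated otherwise, implied constants depend only on an arbitrary $\varepsilon>0$. We use the divisor bound in the form $\sum_{d\mid N}4^{\omega(d)}\ll N^\varepsilon$.

Put $d^*=d$ for odd $d$ and $d^*=2d$ for even $d$. Then
\begin{equation}\label{eq:res}
d\ \Big|\ \binom k2\iff k\equiv0\text{ or }1\text{ modulo each prime power exactly dividing }d^*.
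\end{equation}
Each of these prime powers is at least $3$.

\subsection{Flats and flags}
We refer to \cite{OT92} for arrangements. Let $\A$ be an essential central arrangement in $\C^{\ell+1}$, with linear forms $\lambda_H$ and projectivised complement $U\subset\mathbb P^\ell$. A \emph{flat} is the set of all hyperplanes of $\A$ containing some subspace. For a flat $X$, put $V_X=\bigcap_{H\in X}H$ and $\rk X=\operatorname{codim}V_X$.

If $X\subsetneq Y$ are flats, then $Y\setminus X$ cuts out an essential arrangement in $V_X/V_Y$. Its projectivised complement $U(X,Y)$ is affine. The \emph{beta invariant}
\[
\beta(X,Y)=(-1)^{\dim U(X,Y)}\chi(U(X,Y))
\]
is non-negative, and vanishes exactly when this arrangement is reducible \cite{Cra67}. We write $\beta=\beta(\emptyset,\A)$. A \emph{flag} of length $|\sigma|=k\ge0$ is a chain of flats
\[
\sigma=(\emptyset=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_k\subsetneq X_{k+1}=\A),
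\]
and we put $\beta(\sigma)=\prod_{i=1}^{k+1}\beta(X_{i-1},X_i)$.

Let $\overline U$ be the maximal wonderful model of $U$ \cite{DCP95}. It is smooth and projective, and $\overline U\setminus U$ is a simple normal crossing divisor with one component $D_X$ for each flat $X\ne\emptyset,\A$. A function $\prod\lambda_H^{a_H}$ with $\sum a_H=0$ has order $\sum_{H\in X}a_H$ along $D_X$. The non-empty intersections of components are
\[
D_\sigma=D_{X_1}\cap\dots\cap D_{X_k}\cong\prod_{i=1}^{k+1}\overline U(X_{i-1},X_i),
\]
and this isomorphism respects the boundary divisors. The open stratum of $D_\sigma$ is $U_\sigma\cong\prod_iU(X_{i-1},X_i)$, of dimension $\ell-k$. A small polydisc around a point of $U_\sigma$ meets $U$ in a set which retracts onto a $k$-torus $T_\sigma$. The $i$-th circle of $T_\sigma$ is homologous to the sum of the meridians of the hyperplanes in $X_i$.

\subsection{A vanishing lemma}
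The next lemma is a sheaf-theoretic form of the Morse theory of master functions (cf.\ \cite{Sil96}). We use Artin's theorem that direct image under an affine morphism preserves the perverse degrees $\le0$ \cite[Section 5.2]{Dim04}.

\begin{lemma}\label{lem:van}
Let $Z$ be a smooth projective variety of dimension $m$. Let $D_+\cup D_-$ be a simple normal crossing divisor with affine complement $Z^\circ$. Suppose that some unit $\Phi$ on $Z^\circ$ has a zero along every component of $D_+$ and a pole along every component of $D_-$. Let $j:Z^\circ\to Z\setminus D_+$ be the inclusion, and let $E$ be a local system on $Z^\circ$. Then $H^p_c(Z\setminus D_+,Rj_*E)$ vanishes for $p\ne m$, and has dimension $(-1)^m\chi(Z^\circ)\operatorname{rank}E$ for $p=m$.
\end{lemma}

\begin{proof}
Put $Y=Z\setminus D_-$, and let $G$ be the extension of $E$ by zero to $Y$. The function $\Phi:Y\to\C$ is regular. For $0<\eta\le\infty$, let $\iota_\eta$ be the inclusion of $Y_\eta=\{|\Phi|<\eta\}$ into $Z$.

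We claim that $R\iota_{\eta*}G$ has zero stalks on $D_+$. Near a point of $D_+$ choose coordinates in which $\Phi=z_1^{a_1}\cdots z_r^{a_r}w_1^{-b_1}\cdots w_s^{-b_s}$, with $r\ge1$ and all $a_i,b_i>0$. Let $B$ be a small polydisc. Rescaling $z_1$ identifies $B\cap Y_\eta$ with the product of a disc and $B\cap Y_\eta\cap\{z_1=0\}$, compatibly with the strata. So the cohomology of $G$ on this set equals that of its restriction to $z_1=0$, which is zero. This proves the claim.

The case $\eta=\infty$ gives
\begin{equation}\label{eq:mixed}
H^p_c(Z\setminus D_+,Rj_*E)=H^p(Y,G).
\end{equation}
A point outside $D_+$ has a neighbourhood missing $Y_\eta$ for small $\eta$. Together with the claim, this shows that $\varinjlim_{\eta\to0}R^b\iota_{\eta*}G=0$ for all $b$. Cohomology on the compact space $Z$ commutes with direct limits, so $\varinjlim H^*(Y_\eta,G)=0$. Thus $R\Phi_*G$ is the extension by zero of its restriction to $\C^\times$. Artin's theorem for $Z^\circ\to\C^\times$ places $R\Phi_*G[m]$ in perverse degrees $\le0$. Artin's theorem for $\C$ then shows that \eqref{eq:mixed} vanishes for $p>m$.

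By Verdier duality, the left side of \eqref{eq:mixed} is dual to $H^{2m-p}(Z\setminus D_+,j_!E^\vee)$. This vanishes for $p<m$, by the same argument for $\Phi^{-1}$. Finally, the stalks of $Rj_*E$ on $D_-\setminus D_+$ are cohomology groups of tori of positive dimension, and have Euler characteristic zero. This gives the dimension.
\end{proof}

\section{The flag inequality}\label{sec:flag}

\subsection{Admissible flags}
For every flat $X\ne\A$ choose a hyperplane $h(X)\in\A\setminus X$.

\begin{definition}
A flag $\sigma$ is \emph{admissible} if $h(X_{i-1})\in X_i$ for all $i$.
\end{definition}

All sums over $\sigma$ below run over admissible flags. When $h(X)$ is the least element outside $X$ in a fixed order, the next identity is a case of the expansion in \cite{GLV18}.

\begin{lemma}\label{lem:id}
We have $P(U,\K;t)=\sum_\sigma\beta(\sigma)\,t^{\ell-|\sigma|}(1+t)^{|\sigma|}$.
\end{lemma}

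\begin{proof}
Let $p_X(u)=\sum_{Y\supseteq X}\mu(X,Y)u^{\ell+1-\rk Y}$, where $\mu$ is the M\"obius function, and put $H=h(\emptyset)$. Deconing at $H$ gives
\[
\frac{p_\emptyset(u)}{u-1}=\sum_{Y\not\ni H}\mu(\emptyset,Y)u^{\ell-\rk Y},\qquad
\chi(U(\emptyset,X))=\sum_{H\notin Y\subseteq X}\mu(\emptyset,Y)\quad(H\in X).
\]
By M\"obius inversion, $\sum_{X\supseteq Y\cup\{H\}}p_X(u)=u^{\ell-\rk Y}$ for $H\notin Y$. Hence
\[
p_\emptyset(u)/(u-1)=\sum_{X\ni H}\chi(U(\emptyset,X))\,p_X(u).
\]
Apply this repeatedly to the restrictions to $V_X$, noting that $p_\A=1$. We obtain
\[
p_\emptyset(u)/(u-1)=\sum_\sigma(-1)^{\ell-|\sigma|}\beta(\sigma)(u-1)^{|\sigma|}.
\]
Setting $u=-1/t$ and multiplying by $(-t)^\ell$ gives the result.
\end{proof}

\begin{theorem}\label{thm:flag}
For every local system $L$ on $U$,
\[
P(U,L;t)\preceq\sum_\sigma\beta(\sigma)\,t^{\ell-|\sigma|}P(T_\sigma,L;t).
\]
\end{theorem}

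\begin{proof}
An arbitrary flag $\tau$ determines an admissible subflag $\sigma(\tau)$: take $X_i$ to be the smallest member of $\tau$ containing $h(X_{i-1})$. Let $W_\sigma$ be the union of the strata $U_\tau$ with $\sigma(\tau)=\sigma$. Then $W_\sigma=D_\sigma\setminus D_+$, where $D_+$ is the union of the divisors $D_\sigma\cap D_Y$ such that, for some $i$,
\[
X_{i-1}\subsetneq Y\subsetneq X_i\quad\text{and}\quad h(X_{i-1})\in Y.
\]
Let $D_-$ be the union of the other boundary divisors of $D_\sigma$.

Suppose that $\tau'$ refines $\tau$ and $\sigma(\tau')\ne\sigma(\tau)$. At the first place where these differ, $\sigma(\tau')$ has the smaller flat. So if we list the admissible flags in lexicographic order of their rank sequences, the union of each initial segment of the $W_\sigma$ is closed. Let $\mathcal G$ be the derived direct image of $L$ on $\overline U$. The long exact sequences of this filtration give
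\begin{equation}\label{eq:strata}
\dim H^i(U,L)\le\sum_\sigma\dim H^i_c(W_\sigma,\mathcal G).
\end{equation}

Fix $\sigma$, and let $j:U_\sigma\to W_\sigma$ be the inclusion. The map $\mathcal G|_{W_\sigma}\to Rj_*(\mathcal G|_{U_\sigma})$ is an isomorphism, since in a polydisc around a point of $U_\tau$ both sides compute $H^*(T_\tau,L)$. The cohomology sheaves $E^b$ of $\mathcal G|_{U_\sigma}$ are local systems with fibres $H^b(T_\sigma,L)$. Hence
\[
\dim H^i_c(W_\sigma,\mathcal G)\le\sum_{a+b=i}\dim H^a_c(W_\sigma,Rj_*E^b).
\]
On $U(X_{i-1},X_i)$ consider the unit
\[
\Phi_i=\prod_{H\in X_i\setminus X_{i-1}}\lambda_{h(X_{i-1})}/\lambda_H .
\]
Its order along the divisor of $Y$ is $|X_i\setminus Y|>0$ if $h(X_{i-1})\in Y$, and $-|Y\setminus X_{i-1}|<0$ otherwise. Thus Lemma~\ref{lem:van} applies to $D_\sigma$ with $\Phi=\prod_i\Phi_i$. Only $a=\ell-|\sigma|$ contributes, and it contributes $\beta(\sigma)\dim H^b(T_\sigma,L)$. Now use \eqref{eq:strata}.
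\end{proof}

\subsection{Cyclic covers}
Let $U'\to U$ be a cyclic cover of degree $N$ in which the meridian of $H$ acts by $m_H\in\Z/N\Z$. Put $m(X)=\sum_{H\in X}m_H$ and
\[
g(\sigma)=\gcd(N,m(X_1),\dots,m(X_k)).
\]
The Milnor fibre is the case $N=|\A|$, $m_H=1$. We define the \emph{excess} $\mathcal E(s)=\sum_\delta\mathcal E_\delta s^\delta$ by
\begin{equation}\label{eq:excess}
P(U',\K;t)=P(U,\K;t)+(N-1)\beta\,t^\ell+t^\ell\mathcal E(1/t).
\end{equation}

\begin{corollary}\label{cor:cover}
For every field $\K$ we have
\[
0\preceq\mathcal E(s)\preceq\sum_{|\sigma|\ge1}(g(\sigma)-1)\,\beta(\sigma)\,(1+s)^{|\sigma|}.
\]
\end{corollary}

\begin{proof}
The preimage of $T_\sigma$ consists of $g(\sigma)$ tori. For the upper bound, apply Theorem~\ref{thm:flag} to the direct image of $\K$ and subtract the identity of Lemma~\ref{lem:id}.

For the lower bound we may take $\K=\C$, by universal coefficients. Then $H^*(U',\C)$ is the sum of $H^*(U,\C)$ and the cohomology of $N-1$ local systems of rank one. A generic local system of rank one is acyclic on each $T_\sigma$ with $|\sigma|\ge1$. By Theorem~\ref{thm:flag} its cohomology lies in degree $\ell$, and so has dimension $\beta$. By semicontinuity, $\dim H^\ell(U,L)\ge\beta$ for every $L$ of rank one.
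\end{proof}

\begin{remark}
Suppose that $\gcd(N,m(X))=1$ for every irreducible flat $X\ne\A$ containing $h(\emptyset)$. Then $\mathcal E=0$ for every $\K$, so $H_*(U';\Z)$ is torsion free. This is proved for real arrangements, and conjectured in general, in \cite{Xie26}.
\end{remark}

\begin{example}(Dihedral group)
For $m$ lines in $\C^2$ we have $\beta=m-2$. The only admissible flag of positive length has $g=1$. Hence $b_1(F)=(m-1)+(m-1)(m-2)=(m-1)^2$.
\end{example}

\section{Application to the Milnor fibre}\label{sec:milnor}

\subsection{The braid arrangement}
Let $n\ge4$ and $N=\binom n2$. For $d\mid N$ put
\[
K_d=\Big\{k\Bigm|2\le k\le n-1,\ d\text{ divides }\tbinom k2\Big\}.
\]

\begin{proposition}\label{prop:braid}
For $F_n$ we have $\beta=(n-2)!$ and, with $\varphi$ denoting Euler's function,
\[
\mathcal E(s)\preceq(n-2)!\sum_{1<d\mid N}\varphi(d)\Big(\prod_{k\in K_d}\frac{k+s}{k-1}-1\Big).
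\]
\end{proposition}

\begin{proof}
Setting $x_n=0$, we write $Q_0=\prod_ix_i\prod_{i<j}(x_i-x_j)$ on $\C^{n-1}$. The substitution $y_i=1/x_i$ preserves the complement, descends to $U_n$, and gives
\[
Q_0=\pm\prod_iy_i^{1-n}\prod_{i<j}(y_i-y_j).
\]
We may therefore use the braid arrangement in the $y_i$, with $m_H=1-n$ on the hyperplanes $y_i=0$ and $m_H=1$ on the others.

For $S\subseteq\{1,\dots,n-1\}$, let $X_S$ be the flat of the subspace $\{y_i=0\mid i\in S\}$, and put $r=n-1-|S|$. Then
\[
m(X_S)=\binom{|S|}2-(n-1)|S|=\binom{r+1}2-N.
\]
Choose $h(X_S)=\{y_j=0\}$, where $j$ is the least index outside $S$. The irreducible flats of a braid arrangement are the partitions with one non-trivial block. Hence in an admissible flag with $\beta(\sigma)\ne0$, the flat $X_S$ is followed by some $X_{S'}$ with $S'\supseteq S\cup\{j\}$.

For a given $r'=n-1-|S'|$ there are $\binom{r-1}{r'}$ choices of $S'$, each with $\beta(X_S,X_{S'})=(r-r'-1)!$. Their total weight is $(r-1)!/r'!$. Thus the flags with a given sequence $n-1>r_1>\dots>r_l>0$ have total weight $(n-2)!/(r_1\cdots r_l)$. For these flags $g$ is the greatest common divisor of $N$ and the $\binom{r_i+1}2$. Substitute $g-1=\sum_{1<d\mid g}\varphi(d)$ in Corollary~\ref{cor:cover} and put $k=r+1$.
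\end{proof}

Define $\Pi_d$, $E_\delta(d)$ and $h_d$ by
\[
\Pi_d=\prod_{k\in K_d}\frac k{k-1},\qquad\sum_\delta E_\delta(d)s^\delta=\prod_{k\in K_d}\Big(1+\frac sk\Big),\qquad h_d=E_1(d).
\]
Note that $b_{n-2-\delta}(U_n)=(n-1)!\,E_\delta(1)$.

\begin{lemma}\label{lem:est}
We have $h_d\ll2^{\omega(d)}d^{-1/2}\log n$, and $\Pi_d\ll n^{2/3}$ for $d>1$. Consequently
\[
\sum_{1<d\mid N}\varphi(d)\,\Pi_dh_d^2\ll n^{2/3+\varepsilon}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:res}, any $d^*$ consecutive integers contain at most $2^{\omega(d)}$ elements of $K_d$. Each $k\in K_d$ satisfies $(k-1)^2\ge\binom k2\ge d$. Therefore
\[
\sum_{k\in K_d}\frac1{k-1}\le\frac{2^{\omega(d)}}{\sqrt d}+\frac{2^{\omega(d)}}{d^*}(1+\log n).
\]
This sum bounds both $h_d$ and $\log\Pi_d$. The first term on the right is bounded, and $2^{\omega(d)}/d^*\le2/3$ for $d>1$. The last assertion follows from the divisor bound.
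\end{proof}

\subsection{An arithmetic lemma}
The degree $n-3$ needs a further argument, because $\binom k2$ can share a very large factor with $N$. We show that this happens for few $k$. The use of sign vectors is modelled on \cite{CC92}, and the rank argument is that of \cite{Alo09}.

\begin{lemma}\label{lem:gcd}
We have $\displaystyle G_n:=\sum_{k=2}^{n-1}\frac1k\gcd\Big(N,\binom k2\Big)\ll n(\log n)^{1/2+\varepsilon}$.
\end{lemma}

\begin{proof}
Assume $\varepsilon<1/2$. Let $0<\vartheta\le1/16$ be small in terms of $\varepsilon$, and let $n$ be large. Write $\binom k2/N=a_k/b_k$ in lowest terms, so that the greatest common divisor is $N/b_k$. By Lemma~\ref{lem:est}, the terms with $b_k>n^\vartheta$ contribute at most
\[
\sum_{d\mid N,\ d\le n^{2-\vartheta}}d\,h_d\ll n.
\]

For $2\le B\le n^\vartheta$, let $\nu$ be the number of $k$ with $b_k\le B$. We claim that
\begin{equation}\label{eq:nu}
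\nu\ll\log n+B^\varepsilon.
\end{equation}
Write $M=n(n-1)=\prod p^{v_p}$ and $\omega=\omega(M)\le3\log n$. Define a unit vector $u_k\in\mathbb R^\omega$ with coordinates $\pm(v_p\log p/\log M)^{1/2}$, taking the plus sign exactly when $p\mid k$.

Let $k\ne k'$ and $b_k,b_{k'}\le B$. Factor $M=M_+M_-$, where $M_+$ is the product of the $p^{v_p}$ at which the signs agree. If $f=v_p-\operatorname{ord}_p(b_kb_{k'})$ is positive, then $p^f$ divides both $k(k-1)$ and $k'(k'-1)$. It then divides $k-k'$ if the signs agree, and $k+k'-1$ otherwise. Hence
\[
M_+\mid b_kb_{k'}(k-k'),\qquad M_-\mid b_kb_{k'}(k+k'-1).
\]
So $M_\pm\le2nB^2$, and since $M\ge n^2/2$ we obtain
\[
|u_k\cdot u_{k'}|=\frac{|\log(M_+/M_-)|}{\log M}\le\frac{\log(8B^4)}{\log M}\le\kappa:=\frac{4\log B}{\log n}\le4\vartheta.
\]

Put $j=\lceil12\omega\kappa^2\rceil$. The $\nu\times\nu$ matrix with entries $(u_k\cdot u_{k'})^j$ is a Gram matrix of symmetric tensors. Its rank is therefore at most
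\[
D=\binom{\omega+j-1}j\le(3+3\omega/j)^j.
\]
By the choice of $j$ we have $D\kappa^{2j}\le(3\kappa^2+\frac14)^j\le\frac12$. The squared trace of a real symmetric matrix is at most its rank times the sum of the squares of its entries. Thus $\nu^2\le D(\nu+\nu^2\kappa^{2j})$, which gives $\nu\le2D\le\kappa^{-2j}$. If $j=1$, then $\nu\le2\omega$. Otherwise $j\le24\omega\kappa^2$, and for small $\vartheta$
\[
\log\nu\le48\,\omega\kappa^2\log(1/\kappa)\le576\,\kappa\log(1/\kappa)\log B\le\varepsilon\log B.
\]
This proves \eqref{eq:nu}.

Since $k^2\ge2Na_k/b_k$, the $k$-th term of $G_n$ is at most $n(a_kb_k)^{-1/2}$. The pairs $(a_k,b_k)$ are distinct. By \eqref{eq:nu} and the divisor bound, for every $B\ge2$ the number of $k$ with $b_k\le n^\vartheta$ and $a_kb_k\le B$ is
\[
\ll\min(B^{1+\varepsilon},\ \log n+B^\varepsilon).
\]
Multiplying by $nB^{-1/2}$ and summing over powers of two $B$ proves the lemma.
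\end{proof}

\subsection{The Betti numbers}

\begin{theorem}\label{thm:main}
For all $n\ge4$ and all fields $\K$,
\begin{align*}
b_i(F_n;\K)&=\big(1+O(n^{-1/3+\varepsilon})\big)\,b_i(U_n),\qquad0\le i\le n-4,\\
b_{n-3}(F_n;\K)&=\big(1+O((\log n)^{-1/2+\varepsilon})\big)\,b_{n-3}(U_n),\\
b_{n-2}(F_n;\K)&=\big(1+O(n^{-1}(\log n)^{1/2+\varepsilon})\big)\,n!/2.
\end{align*}
The implied constants depend only on $\varepsilon$.
\end{theorem}

\begin{proof}
For $1\le\delta\le n-2$, Corollary~\ref{cor:cover} and Proposition~\ref{prop:braid} give
\begin{equation}\label{eq:ratio}
0\le\frac{\mathcal E_\delta}{b_{n-2-\delta}(U_n)}\le\frac1{n-1}\sum_{1<d\mid N}\varphi(d)\,\Pi_d\,\frac{E_\delta(d)}{E_\delta(1)}.
\end{equation}
The quotient $E_\delta(d)/E_\delta(1)$ is non-increasing in $\delta$. Indeed, $E_\delta(1)=\sum_ic_iE_{\delta-i}(d)$ with $c_i\ge0$ independent of $\delta$. By Newton's inequalities, each $E_{\delta-i}(d)/E_\delta(d)$ is non-decreasing for $\delta\le|K_d|$, and $E_\delta(d)=0$ for larger $\delta$.

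For $\delta\ge2$ the quotient is therefore at most $E_2(d)/E_2(1)\ll h_d^2$. Lemma~\ref{lem:est} now gives the first formula.

Next, $\Pi_d-1\le\Pi_d\log\Pi_d\le2\Pi_dh_d$, so $\Pi_dh_d\le h_d+2\Pi_dh_d^2$. Also $\sum_{d\mid N}\varphi(d)h_d=G_n$. By Lemmas~\ref{lem:est} and~\ref{lem:gcd},
\[
\sum_{1<d\mid N}\varphi(d)\,\Pi_dh_d\ll n(\log n)^{1/2+\varepsilon}.
\]
As $E_1(1)\gg\log n$, the second formula follows from \eqref{eq:ratio}. The same estimates give $\mathcal E_0\ll(n-1)!\,(\log n)^{1/2+\varepsilon}$. The third formula follows from \eqref{eq:excess}, since $N\beta=n!/2$ and $b_{n-2}(U_n)=(n-1)!$.
\end{proof}

\subsection{Type $B$}

\begin{theorem}\label{thm:B}
Let $W$ be of type $B_n$, $n\ge3$. For all fields $\K$,
\begin{align*}
b_i(F;\K)&=\big(1+O(n^{-1/4+\varepsilon})\big)\,b_i(U),\qquad0\le i\le n-3,\\
b_{n-1}(F;\K)&=\big(1+O(n^{-1+\varepsilon})\big)\,2^{n-1}n\cdot n!.
\end{align*}
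\end{theorem}

\begin{proof}
Here $N=n^2$ and $\beta=2^{n-1}(n-1)!$. Define $X_S$ and $h(X_S)$ as in Proposition~\ref{prop:braid}, using the standard coordinates, and put $r=n-|S|$. Then $|X_S|=(n-r)^2$. Again only flags of the $X_S$ contribute, and a step from $r$ to $r'$ has total weight $2^{r-r'-1}(r-1)!/r'!$. So the flags with sequence $n>r_1>\dots>r_l>0$ have total weight $\beta/\prod_i(2r_i)$, and $g=\gcd(n,r_1,\dots,r_l)^2$. Hence
\[
\mathcal E(s)\preceq\beta\sum_{1<m\mid n}m^2\big(f_m(s)-1\big),\qquad f_m(s)=\prod_{0<r<n,\ m\mid r}\frac{2r+1+s}{2r},
\]
while $\beta f_1(s)=\sum_\delta b_{n-1-\delta}(U)s^\delta$. We have
\[
f_1(0)\asymp n^{1/2},\qquad f_m(0)\ll n^{1/(2m)},\qquad f_m'(0)/f_m(0)\ll(\log n)/m.
\]
As in Theorem~\ref{thm:main}, the relative excess for $\delta\ge2$ is
\[
\ll n^{-1/2}(\log n)^2\sum_{1<m\mid n}n^{1/(2m)}\ll n^{-1/4+\varepsilon}.
\]
Likewise $\mathcal E_0\ll\beta\log n\sum_{1<m\mid n}m\,n^{1/(2m)}\ll\beta n^{1+\varepsilon}$. Now use \eqref{eq:excess}.
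\end{proof}

\section{Isotypic components}\label{sec:iso}

The group $\Sym_n$ acts on $F_Q=\{Q_0^2=1\}$, which consists of two copies of $F_n$. From now on $B_n$ denotes the braid group, and $\C_\zeta$ is the character sending each standard generator to the root of unity $\zeta$. Let $E$ be an irreducible $\Sym_n$-module, with multiplicity $m_i$ in the $\zeta$-eigenspace of the monodromy on $H^i(F_Q;\C)$. The Wang sequence gives
\[
\dim H^i(B_n,E\otimes\C_\zeta)=m_i+m_{i-1}.
\]

Let $V=V_0\oplus V_1$ be a super vector space of dimension $v\ge1$, and let $\Sym_n$ act on $V^{\otimes n}$ with Koszul signs. The irreducible module of a partition $\lambda$ occurs in $V^{\otimes n}$ exactly when $\lambda_{\dim V_0+1}\le\dim V_1$ \cite{BR87}. We shall bound
\[
h_{n,j}=\dim H^{n-j}(B_n,V^{\otimes n}\otimes\C_\zeta).
\]
Assume that $\zeta^2$ has order $d>1$. Put $e=d^*$, which is the smaller of the orders of $\pm\zeta$.

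\subsection{The quantum shuffle algebra}
Take an ordered homogeneous basis of $V$ as an alphabet. A word has a degree $\alpha\in\mathbb N^v$, a length $|\alpha|$, and a number $p(\alpha)$ of odd letters. Define
\begin{gather*}
\langle\alpha,\alpha'\rangle=(-\zeta)^{|\alpha||\alpha'|}(-1)^{p(\alpha)p(\alpha')},\qquad\rho(\alpha)=(-\zeta)^{|\alpha|}(-1)^{p(\alpha)},\\
\theta(\alpha)=\langle\alpha,\alpha\rangle/\rho(\alpha)=\zeta^{|\alpha|(|\alpha|-1)}.
\end{gather*}
We apply these functions to homogeneous elements through their degrees.

The quantum shuffle algebra $H$ \cite{Ros98} has the words as a basis. The product of $u$ and $w$ is the sum of their shuffles, with a factor $\langle x,x'\rangle$ whenever a letter $x'$ of $w$ is placed before a letter $x$ of $u$. It is a braided Hopf algebra under deconcatenation $a\mapsto\sum a_1\otimes a_2$, with antipode
\[
S(x_1\cdots x_n)=(-1)^n\prod_{i<j}\langle x_i,x_j\rangle\,x_n\cdots x_1 .
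\]
Thus $S^2(a)=\theta(a)a$. Also $S(ab)=\langle a,b\rangle S(b)S(a)$. For $a$ of positive length we have
\begin{equation}\label{eq:anti}
\sum\langle a_1,a_2\rangle^{-1}\theta(a_2)^{-1}S(a_2)a_1=0,
\end{equation}
since $S$ maps the left side to $\sum S(a_1)a_2$.

Ellenberg, Tran and Westerland \cite{ETW17} identify the homology of $B_n$ with coefficients in the $n$-th power of a braided vector space with the Ext groups of the shuffle algebra for the negated braiding. In our case this gives
\begin{equation}\label{eq:etw}
h_{n,j}=\sum_{|\gamma|=n}\dim\Tor^H_j(\C,\C)_\gamma .
\end{equation}
Dualising the coefficients replaces $\zeta$ by its complex conjugate, and does not affect the dimensions.

\subsection{Twisted Hochschild homology}
Let $A$ be a graded algebra and $\psi$ a character of the grading group. Take a graded free bimodule resolution of $A$ and impose the relations $aw=\psi(a)wa$. We denote the homology of the quotient by $\HH^\psi_*(A)$.

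\begin{lemma}\label{lem:split}
Fix $\gamma$ and put $\psi(\alpha)=\langle\alpha,\gamma\rangle/\rho(\alpha)$. Then $\Tor^H_j(\C,\C)_\gamma$ is a direct summand of $\HH^\psi_j(H)_\gamma$.
\end{lemma}

\begin{proof}
Let $R\to\C$ be a graded free resolution by left $H$-modules. Let $H$ act on $R\otimes H$ by right multiplication on the second factor, and on the left by
\[
a(r\otimes b)=\sum\langle a_2,r\rangle\,a_1r\otimes a_2b .
\]
This resolves the bimodule $H$. Filtering by length in $R$ shows that its terms are free bimodules. Let $C$ be the quotient computing $\HH^\psi_*(H)$. The augmentation of the second factor gives a chain map $C\to\C\otimes_HR$.

It suffices to show that $r\mapsto r\otimes1$ is a well-defined section in degree $\gamma$. Suppose that $a$ has positive length and $ar$ has degree $\gamma$. In $C$ we have
\[
ar\otimes1=\sum\langle a_2,r\rangle\,a_1\big(r\otimes S(a_2)\big)=\sum\langle a_2,r\rangle\psi(a_1)\,r\otimes S(a_2)a_1 .
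\]
Since $\deg r=\gamma-\deg a_1-\deg a_2$, the coefficient equals $\psi(a)\langle a_1,a_2\rangle^{-1}\theta(a_2)^{-1}$. The sum vanishes by \eqref{eq:anti}.
\end{proof}

We next recall the Lyndon filtration (cf.\ \cite{Lec04}). Every word is uniquely a non-increasing concatenation of Lyndon words. Let $u\circ w$ be obtained by merging the factorisations of $u$ and $w$. By Radford's theorem \cite{Rad79}, this is the lexicographically largest shuffle of $u$ and $w$, and it arises only by shuffling whole factors. In particular, it increases strictly when $u$ or $w$ is replaced by a larger word of the same length.

So the lexicographic order filters $H$, and $\gr H$ is a twisted tensor product of algebras $\Gamma_y$, one for each Lyndon word $y$. Here $\Gamma_y$ is spanned by the words $y^k$, which multiply by Gaussian binomial coefficients at $\langle y,y\rangle$. For $y<y'$, $a\in\Gamma_y$ and $a'\in\Gamma_{y'}$ we have $aa'=\langle a,a'\rangle a'a$. If $m_y$ is the order of $\langle y,y\rangle$, then
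\[
\Gamma_y\cong\C[w]/(w^{m_y})\otimes\C[z],
\]
where $w$ has weight $1$ and $z$ has weight $m_y$, the weight counting copies of $y$.

\begin{lemma}\label{lem:one}
Let $m=m_y$, and twist $\Gamma_y$ by the character $k\mapsto\xi^k$ of the weight. If $\HH^\xi_*(\Gamma_y)$ is non-zero in weight $k>0$, then $\xi^m=\xi^k=1$. Moreover,
\[
\sum_{j,k}\dim\HH_j^\xi(\Gamma_y)_k\,t^jx^k\preceq\Lambda_m(x,t),
\]
where $\Lambda_1=\dfrac{1+tx}{1-x}$ and $\Lambda_m=\dfrac{(1+tx)(1+tx^m)}{(1-x)(1-t^2x^m)}$ for $m\ge2$.
\end{lemma}

\begin{proof}
The homology of $\C[z]$ is computed by multiplication by $(1-\xi^m)z$ on $\C[z]$. For $m\ge2$, that of $A=\C[w]/(w^m)$ is computed by the periodic complex
\[
A\leftarrow A(-1)\leftarrow A(-m)\leftarrow A(-m-1)\leftarrow A(-2m)\leftarrow\cdots .
\]
Up to non-zero scalars, its maps are alternately $(1-\xi)w$ and $(1+\xi+\dots+\xi^{m-1})w^{m-1}$. The tensor product of these complexes has Poincar\'e series $\Lambda_m$.

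If $\xi^m\ne1$, both complexes are exact in positive weight. If $\xi^m=1$ and $\xi\ne1$, every second map of the periodic complex is zero, and all homology lies in weights divisible by $m$. If $\xi=1$ there is nothing to prove.
\end{proof}

\begin{proposition}\label{prop:major}
We have
\[
\sum_{n,j}h_{n,j}\,x^nt^j\preceq\prod_y\Lambda_{m_y}(x^{|y|},t),
\]
where $y$ runs only over the Lyndon words for which $e$ divides $m_y|y|$.
\end{proposition}

\begin{proof}
Fix $\gamma$ and take $\psi$ as in Lemma~\ref{lem:split}. Filtering the Hochschild complex by the merged word gives
\[
\dim\Tor_j^H(\C,\C)_\gamma\le\dim\HH^\psi_j(H)_\gamma\le\dim\HH_j^\psi(\gr H)_\gamma .
\]
The last space is graded by the families of weights $(k_y)$ with $\sum_yk_y\deg y=\gamma$. Fix one such family. Let $\gamma_{<y}$ and $\gamma_{>y}$ be the parts of this sum coming from words smaller and larger than $y$.

The twisted tensor product of free bimodule resolutions of the $\Gamma_y$ is a free bimodule resolution of $\gr H$ (cf.\ \cite{BO08}). Write its factors in decreasing order. Moving $a\in\Gamma_y$ to the $y$-factor produces $\langle a,\gamma_{>y}\rangle$ from the left and $\langle a,\gamma_{<y}\rangle$ from the right. So the relations defining $\HH^\psi$ are imposed in each factor separately, and the component we have fixed is
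\[
\bigotimes_y\HH^{\xi_y}_*(\Gamma_y)_{k_y},\qquad
\xi_y=\psi(y)\frac{\langle y,\gamma_{<y}\rangle}{\langle y,\gamma_{>y}\rangle}=\frac{\langle y,y\rangle^{k_y}\langle y,\gamma_{<y}\rangle^2}{\rho(y)} .
\]

Suppose that this component is non-zero. From the definitions, for every integer $u\ge0$,
\[
\theta(\gamma_{<y}+k_y\deg y)=\xi_y^{k_y}\,\theta(\gamma_{<y}),\qquad
\theta(\gamma_{<y}+um_y\deg y)=\xi_y^{um_y}\,\theta(\gamma_{<y}).
\]
By Lemma~\ref{lem:one} and induction, the first identity gives $\theta(\gamma_{<y})=1$ for every $y$ with $k_y>0$. For such $y$ the second identity shows that $d\mid\binom k2$ for every $k$ in the progression $|\gamma_{<y}|+um_y|y|$.

By \eqref{eq:res}, this progression takes only the values $0$ and $1$ modulo each prime power exactly dividing $e$. If it were not constant modulo one of them, its difference would be $\pm1$ and it would take at least three values. Hence $e\mid m_y|y|$. The result now follows from \eqref{eq:etw} and Lemma~\ref{lem:one}.
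\end{proof}

\begin{theorem}\label{thm:slope}
Let $c$ be the number of Lyndon words of length at most $e/2$ in $v$ letters.
\begin{enumerate}
\item We have $H^i(B_n,V^{\otimes n}\otimes\C_\zeta)=0$ for $i<(1-2/e)n-c$.
\item If $V_0,V_1\ne0$ and $e\mid n$, then this group is non-zero for $i=(1-2/e)n$.
\item If $t>v^{e/2}$, then $\sum_jh_{n,j}t^j\ll n^{c-1}t^{2n/e}$, with a constant depending on $\zeta$, $V$ and $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
In Proposition~\ref{prop:major}, the monomials $x^{|y|}$, $tx^{m_y|y|}$ and $t^2x^{m_y|y|}$ have the form $x^nt^j$ with $j\le2n/e$. So does $tx^{|y|}$, unless $|y|<e/2$. Each exceptional monomial is used at most once. Thus $h_{n,j}=0$ for $j>2n/e+c$, which is part (1).

For part (2), one of the letters $y$ has $m_y=e$. Its shuffle algebra $\Gamma_y$ is a retract of $H$, and $\Tor^{\Gamma_y}_{2k}(\C,\C)$ is non-zero in weight $ke$.

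For part (3), put $x=t^{-2/e}u$. At most $c$ words have $m_y\ge2$ and $m_y|y|=e$, and each contributes a factor $(1-u^e)^{-1}$. Every other denominator $1-t^2x^{m_y|y|}$ has $m_y|y|\ge2e$. There are at most $v^l$ words of length $l$, and $t^{-2/e}<1/v$. So the remaining product converges and is holomorphic on a disc $|u|<1+\eta$ with $\eta>0$. The coefficient of $u^n$ is therefore $O(n^{c-1})$.
\end{proof}

\section{Application to Gauss sums}\label{sec:gauss}

\subsection{Sums over primes}
Let $\chi$ be a character of $\Fq^\times$ of order $o\ge3$, and let $\Psi$ be a non-trivial additive character of $\Fq$. For a monic irreducible $\pi\in\Fq[x]$ define
\[
G_\chi(\pi)=\sum_{a\bmod\pi}\chi(\mathrm N a)\,\Psi(\operatorname{res}(a/\pi)).
\]
Here $\mathrm N$ is the norm from $\Fq[x]/(\pi)$ to $\Fq$, and $\operatorname{res}$ is the coefficient of $x^{-1}$ at infinity. Put $e=o/2$ if $o\equiv2\pmod4$, and $e=o$ otherwise.

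\begin{theorem}\label{thm:gauss}
Let $c$ be the number of binary Lyndon words of length at most $e/2$. If $q>2^e$, then
\[
\sum_{\deg\pi=n}\frac{G_\chi(\pi)}{q^{n/2}}\ll n^{c-2}\,q^{(\frac12+\frac1e)n},
\]
where the implied constant depends only on $q$.
\end{theorem}

\begin{proof}
The reduction to braid group cohomology follows \cite{Ma26}. For a monic polynomial $f$ with roots $x_i$, put $\Delta(f)=\prod_{i\ne j}(x_i-x_j)$. Since $\operatorname{res}(a/\pi)$ is the trace of $a/\pi'$, the Hasse--Davenport relation gives
\[
G_\chi(\pi)=(-1)^{n-1}g^n\chi(\Delta(\pi)),
\]
where $g$ is the Gauss sum of $\chi$ over $\Fq$ and $|g|=q^{1/2}$. So it suffices to bound $\sum_\pi\chi(\Delta(\pi))$.

Let $E_i$ be the representation of the hook $(n-i,1^i)$. The indicator function of the $n$-cycles is $\frac1n\sum_{i=0}^{n-1}(-1)^i\operatorname{tr}_{E_i}$. Let $\mathrm{Conf}_n$ be the space of monic squarefree polynomials of degree $n$ over $\overline{\mathbb F}_q$, and let $\mathcal L$ be the Kummer sheaf of $\chi(\Delta)$. The trace formula and Deligne's bound on weights \cite{Del80} give
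\[
\Big|\sum_\pi\chi(\Delta(\pi))\Big|\le\frac1n\sum_{i,j}\dim H_c^{n+j}(\mathrm{Conf}_n,E_i\otimes\mathcal L)\,q^{(n+j)/2}.
\]
The ordered configuration space has a smooth compactification over $\Z$ with relative normal crossing boundary, and the pullback of $\mathcal L$ is tame. Its cohomology therefore agrees, as a $\Sym_n$-module, with that over $\C$. By Poincar\'e duality, the dimension above equals $\dim H^{n-j}(B_n,E_i\otimes\C_\zeta)$ for a primitive $o$-th root of unity $\zeta$.

Every hook occurs in $V^{\otimes n}$ when $\dim V_0=\dim V_1=1$. The right side is thus at most $n^{-1}q^{n/2}\sum_jh_{n,j}q^{j/2}$. Apply part (3) of Theorem~\ref{thm:slope} with $v=2$ and $t=q^{1/2}$.
\end{proof}

\subsection{Some remarks}
Theorem~\ref{thm:gauss} is an upper bound. Part (2) of Theorem~\ref{thm:slope} shows that no better vanishing slope is available, but we do not prove a matching lower bound for the sum. The constant $c$ grows with $\dim V$, so Theorem~\ref{thm:slope} does not determine the slope of an entire eigenspace.

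Theorem~\ref{thm:main} is asymptotic, and we do not obtain an exact formula for $b_i(F_n)$. In type $B_n$ our estimates leave out the degree $n-2$. Theorem~\ref{thm:flag} applies to type $D_n$, but we have not derived asymptotic formulae there.

\appendix
\section{Numerical comparison}\label{sec:app}

Table~\ref{tab} lists the bounds for $(b_0,b_1,\dots)$ given by Corollary~\ref{cor:cover}, with the flags of Section~\ref{sec:milnor}. The middle column is taken from \cite{Zha22}. The upper bound is attained in types $A_3$ and $A_4$. In type $B_n$ with $n$ prime the two bounds coincide, so the homology is torsion free, as also follows from \cite{Xie26}.

\begin{table}[h]
\centering
\begin{tabular}{c|lll}\hline
&Lower bound&Computed&Upper bound\\\hline
$A_3$&$1,5,16$&$1,7,18$&$1,7,18$\\
$A_4$&$1,9,26,78$&$1,9,28,80$&$1,9,28,80$\\
$A_5$&$1,14,71,154,456$&$1,14,73,206,506$&$1,14,79,234,528$\\
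$B_3$&$1,8,79$&$1,8,79$&$1,8,79$\\
$B_4$&$1,15,71,825$&$1,15,73,827$&$1,15,107,861$\\
$B_5$&$1,24,206,744,10161$&$1,24,?,?,?$&$1,24,206,744,10161$\\\hline
\end{tabular}
\vspace{2mm}
\caption{Betti numbers of $F$ in low ranks}\label{tab}
\end{table}

\end{document}
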